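\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Polynomial Julia sets without nearly neutral cycles have finitely many ergodic components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every polynomial whose multipliers stay away from the unit circle, area on the Julia set is shown to have finitely many ergodic components, and at most one if the polynomial is $z^d+c$. No hypothesis on combinatorics or a priori bounds is needed.
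\end{abstract}

\section{Introduction}

In September 2026 Ye \cite{Ye} reproved Sullivan's no-wandering-domains theorem from a single count: a puncture adds $2\pi$ to the hyperbolic area of a sphere, and each step of the dynamics calls for boundedly many new punctures. The count has travelled quickly. Prochorov, Rempe and Waterman \cite{PRW} used it to exclude wandering domains with bounded orbits. Petersen \cite{Pe} applied it inside the Julia set, showing that the nested little Julia sets of an infinitely renormalizable quadratic polynomial intersect in a set of zero area. Lim \cite{Li} extended this to all wandering continua of polynomials, and asked whether a forward invariant subset of a Julia set on which the map is injective must have zero area.

These results tell us where the area is not. But Julia sets of positive area do exist \cite{BC,AL}, and the basic question about the area they carry is whether it has finitely many ergodic components, and only one in the quadratic case. For interval maps this was settled by Blokh and Lyubich \cite{BlL}. The complex question goes back at least to the problem list \cite{BiL}. The closest earlier result is that of Prado \cite{Pr}, who proved ergodicity for real unimodal polynomials, for Yoccoz polynomials and for a class of infinitely renormalizable ones. His proofs rest on puzzles and a priori bounds, which are not available for general infinitely renormalizable maps.

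This note shows that the area count can replace those tools, in every degree and for every combinatorics, unless the polynomial has cycles that are arbitrarily close to being neutral. So nearly neutral cycles are the only possible source of a counterexample, both to the ergodicity question and to Lim's question for polynomials. The remaining case is not settled here. It includes the Cremer and Siegel examples of \cite{BC}.

Background on holomorphic dynamics can be found in \cite{Mi,McM}, and the classical estimates of Koebe, Landau, Gr\"otzsch and Beurling in \cite{Ah,GM}.

Let $f$ be a polynomial of degree $d\ge2$, with filled-in Julia set $K$, Julia set $J$ and set of critical points $\Crit$. Say that $f$ has \emph{gap} $\Lambda>1$ if no cycle has a multiplier $\lambda$ with $1/\Lambda<|\lambda|<\Lambda$. Thus $f$ has a gap exactly when it has no neutral cycle and its multipliers do not accumulate on the unit circle. Write $z_i=f^i(z)$, let $D(z,r)$ be the Euclidean disk, and put $\dens(E,A)=\Area(E\cap A)/\Area(A)$. All sets are measurable, and $E$ is \emph{forward invariant} if $f(E)\subset E$.

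\begin{theorem}\label{main}
Let $f$ be a polynomial of degree $d\ge 2$ with gap $\Lambda$.
\begin{enumerate}
\item[(a)] $J$ contains at most $N(d,\Lambda)<\infty$ pairwise disjoint forward invariant sets of positive area. In particular, area on $J$ has finitely many ergodic components.
\item[(b)] If $E\subset J$ is forward invariant and has positive area, then
$$\limsup_{s\to0}\dens(E,D(\gamma,s))=1$$
for some critical point $\gamma$. In particular, $f$ is not injective on $E$.
\item[(c)] If $f(z)=z^d+c$, then any two forward invariant subsets of $J$ of positive area meet in a set of positive area. In particular, $f$ is ergodic on $J$. Moreover, the $\omega$-limit set of almost every point of $J$ is the postcritical set.
\end{enumerate}
\end{theorem}

The proof has three parts. The area count of \cite{Ye,Pe}, together with a lemma of Brouwer, shows that no iterate is close to the identity on any disk. This gives every invariant set a definite share of a neighbourhood of some critical point at \emph{all} small scales. A second count, in the spirit of Benjamini and Schramm \cite{BS}, shows that it takes almost the whole neighbourhood at \emph{some} small scales.

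Fix $f$ with gap $\Lambda$. Let $P_n$ be the set of critical values of $f^n$, so that $|P_n|\le dn$ and $f^i(P_n)\subset P_{n+i}$. When $|P_n|\ge2$, let $A_n$ be the hyperbolic area measure of $\C\setminus P_n$, for curvature $-1$. The map $f^i$ is a covering over $\C\setminus P_{n+i}$. Hence Gauss--Bonnet and the Schwarz lemma give
\begin{equation}\label{area}
A_n(\C)\le 2\pi dn,\qquad A_n(B)\le A_{n+i}(f^i(B))\quad\text{if $f^i$ is injective on $B$.}
\end{equation}

We also need Brouwer's lemma on translation arcs \cite{Br,Gu}. Let $h$ be an orientation preserving homeomorphism of the plane. Let $\alpha$ be an arc from $x$ to $h(x)\ne x$ that meets $h(\alpha)$ only in end points of $\alpha$. The lemma says that if $h^k(\alpha)$ meets $\alpha$ for some $k\ge2$, then some Jordan curve in $\alpha\cup h(\alpha)\cup\dots\cup h^k(\alpha)$ surrounds a fixed point of $h$.

\begin{lemma}\label{identity}
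There is $\eta=\eta(d,\Lambda)>0$ such that no iterate $f^a$, $a\ge1$, satisfies $|f^a-\id|\le\eta r$ on a disk $D(z,r)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $\eta\to0$ and, for each term, a polynomial $f$ of degree $d$ with gap $\Lambda$ and an iterate $F=f^a$ with $|F-\id|\le\eta r$ on some $D(z,r)$. Take $a$ minimal for the given $f$ and $\eta$. Limits and $o(1)$ refer to this sequence, and we pass to subsequences freely. Because of the gap, $F$ has no fixed point at which $F'=1+o(1)$.

Call a set $W$ \emph{thin} if there is $\eps=o(1)$ such that every $w\in W$ is the centre of a disk $D(w,t)$ on which $|F-\id|\le\eps t$. By Cauchy's estimate, $F^{10}$ is then injective on $D(w,t/2)$. Thin sets have two properties.
\begin{enumerate}
\item[(T1)] $F'=1+o(1)$ on $W$, and $F$ is injective on $W$. Indeed, if $F(w)=F(w')$ and the corresponding radii satisfy $t\ge t'$, then $|w-w'|\le2\eps t$.
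\item[(T2)] The union of the sets $f^i(W)$, $0\le i\le10a$, is thin. Indeed, $f^i$ is univalent on $D(w,t/2)$ and commutes with $F$, so Koebe's theorem applies.
\end{enumerate}

\emph{Step 1: a thin disk of large hyperbolic area.}
Let $\phi$ be the inverse branch of $F$ that is close to the identity near $z$. Take the largest disk centred at $z$ to which $\phi$ extends. Its radius is finite and at least $(1-o(1))r$, and its boundary contains a point of $P_a$ across which $\phi$ does not extend. After an affine conjugation the disk is $\D$ and that point is $1$. Thus $z=0$ and $r\le1+o(1)$.

The maps $\phi$ are univalent, with $\phi(0)\to0$ and $\phi'(0)\to1$, so they form a normal family. If a limit were not the identity, Hurwitz's theorem would give fixed points of $F$ with $F'\to1$. Hence $\phi\to\id$ and $F\to\id$ locally uniformly in $\D$.

Fix $k\ge2$. We claim that $P_a$ eventually meets the annulus
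$$2^{-k-1}<|w-1|<2^{-k+1}.$$
If not, continue $\phi$ once around the circle $|w-1|=2^{-k}$, along a fixed chain of disks in the annulus. Each continuation is univalent and tends to the identity on an open subset of its disk, hence locally uniformly on that disk. So $F\to\id$ on the circle, and by the maximum principle also inside it. But then $\phi$ extends across $1$. This proves the claim.

Now compare $\C\setminus P_a$ with the plane punctured at $1$ and at a point of $P_a$ in the annulus. This shows that $A_a(D(1-2^{-k},2^{-k-2}))$ is eventually larger than an absolute positive constant. These disks are pairwise disjoint. So if $\theta\to1$ slowly enough, then $B=D(0,\theta)$ is thin and $A_a(B)\to\infty$.

\emph{Step 2: a root of $F$.}
By \eqref{area}, each of the sets $f^i(B)$, $0\le i<a$, has $A_{2a}$-measure at least $A_a(B)$, while the total measure is at most $4\pi da$. Hence some point lies in $f^{i_1}(B),\dots,f^{i_p}(B)$, where $i_1<\dots<i_p<a$ and $p\to\infty$. The differences $j=i_l-i_1$ generate a subgroup of $\Z/a\Z$ of order $m\ge p$. Put $b=a/m$ and $g=f^b$, so that $g^m=F$.

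The set $f^i(B)$ meets $f^{i+a}(B)$ for all $i\ge0$. It meets $f^{i+j}(B)$ for all $i\ge a$ and all the differences $j$. Therefore
$$W=\bigcup\{f^i(B): 0\le i<3a,\ b\text{ divides }i\}$$
is connected. It contains $B$ and $g(B)$, so $W^*=\bigcup_{k=0}^{m+2}g^k(W)$ is connected too. By (T2), $W^*$ is thin.

Every compact subset of $W^*$ lies in a closed Jordan domain $X$ with $\partial X\subset W^*$. By (T1), the argument principle and the maximum principle, $F$ is injective on $X$ and $F'=1+o(1)$ there. Hence $g$ is injective on $X$ and has no fixed point in $X$.

\emph{Step 3: Brouwer's lemma.}
Call a set \emph{free} if it is disjoint from its image under $g$. We claim:
\begin{equation}\label{free}
\text{no free segment in $B$ contains both $y$ and $g^k(y)$ with $2\le k\le m+2$.}
\end{equation}
Suppose one does. Thicken it to a free closed topological disk. Enlarge this disk continuously within $W$ until it first meets its image. This can be done because $W$ is connected and meets $g(W)$.

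At first contact there is a boundary point $x$ such that $g(x)$ is also a boundary point. Join $x$ to $g(x)$ by an arc $\alpha$ through the interior of the disk that passes through $y$ and $g^k(y)$. Then $\alpha$ meets $g(\alpha)$ only in end points, and $g^k(\alpha)$ meets $\alpha$. Choose $X$ as in Step 2 containing $\alpha,\dots,g^k(\alpha)$, and extend $g|_X$ to a homeomorphism of the plane. Brouwer's lemma gives a fixed point of $g$ in $X$, which is impossible.

\emph{Step 4: $g$ is closer to the identity than $F$.}
Let $w\in D(0,r/2)$, and put $\delta=|F(w)-w|\le\eta r$ and $\tau=g(w)-w$. We show that $|\tau|\le\delta/2$. This gives $|g-\id|\le\eta r/2$ on $D(0,r/2)$, contradicting the minimality of $a$.

Suppose $|\tau|>\delta/2$. By \eqref{free} with $k=m$, the segment $[w,F(w)]$ contains a point $x$ together with $g(x)$. The map $g$ is univalent on $D(x,r/4)\subset B$. With $\mu=g'(x)$, Koebe's theorem gives
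$$g(x+h)-(x+h)=O(\eta r)+(\mu-1)h+O(|\mu||h|^2/r),\qquad |h|\le r/8.$$
If $\mu$ stayed away from $1$, Rouch\'e's theorem would give a fixed point of $g$ in $B$. So $\mu\to1$. It follows that $|\tau|\le(1+o(1))\delta$ and that
$$g(\zeta)=\zeta+\tau+o(\delta)\qquad\text{on }D(w,20\delta).$$
Since $|F(w)-w|<2|\tau|$, we can choose $i,i'\in\{0,1,2\}$ with
$$\Bigl|\operatorname{Re}\frac{g^{i'}(F(w))-g^i(w)}{\tau}\Bigr|\le0.6 .$$
The map $g$ increases $\operatorname{Re}(\zeta/\tau)$ by $1+o(1)$. So the segment from $g^i(w)$ to $g^{m+i'}(w)$ is free, contradicting \eqref{free}.
\end{proof}

Lemma \ref{identity} will be used in the following form.

\begin{lemma}\label{returns}
For each $H\ge1$ there is $M=M(H,d,\Lambda)$ with the following property. Given $z,y\in\C$ and $r,s>0$, there are at most $M$ times $j\ge0$ such that $f^j$ is univalent on $D(z,r)$ and
$$|f^j(z)-y|\le Hs,\qquad s/H\le r|(f^j)'(z)|\le Hs .$$
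\end{lemma}

\begin{proof}
The maps $\zeta\mapsto(f^j(z+r\zeta)-y)/s$ lie in a compact family of univalent functions on $\D$ that depends only on $H$. If there are too many of them, then two, with times $j<j'$, differ by less than $\eta/(8H)$ on $D(0,1/2)$. The set $f^j(D(z,r/2))$ contains $D(z_j,s/(8H))$. On this disk $f^{j'-j}$ violates Lemma \ref{identity}.
\end{proof}

We next follow an orbit until it first comes near a critical point. Let $G$ be the Green's function of $f$ and put $\Omega_n=\{G<d^{-n}\}$. The components of $\Omega_n$ are simply connected, and $f:\Omega_{n+1}\to\Omega_n$ is proper. Write $\rho_n$, $\dist_n$ and $B_n(x,t)$ for the hyperbolic density, distance and balls of $\Omega_n$. Different components are at infinite distance. The density $\rho_n$ is comparable to the reciprocal of the distance to $\partial\Omega_n$, so it increases to $\infty$ on $J$.

For $x\in K$, the contraction of $f^j:\Omega_{n+j}\to\Omega_n$ at $x$ is measured by
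$$\ell_n^j(x)=\log\frac{\rho_{n+j}(x)}{\rho_n(x_j)\,|(f^j)'(x)|}\ge0 .$$
By the theorems of Landau and Koebe there are absolute constants $r_0,r_1>0$ such that:
\begin{enumerate}
\item[(L)] If $\ell_n^j(x)\le1$, then $f^j$ is univalent on $D(x,2r_0/\rho_{n+j}(x))$. The image of $D(x,r_0/\rho_{n+j}(x))$ contains $B_n(x_j,r_1)$ and has comparable area.
\end{enumerate}

\begin{lemma}\label{blaschke}
There are $R_0$ and $C$, depending only on $d$, with the following property. Let $h:\D\to\D$ be proper and holomorphic of degree at most $d$. Let $u=-\log\|Dh\|$, where the norm is hyperbolic. At every point $x$ at hyperbolic distance at least $R_0$ from the critical points $\gamma$ of $h$,
$$u(x)\le1\qquad\text{and}\qquad u(x)\le C\sum_\gamma e^{-\frac32\dist(x,\gamma)} .$$
\end{lemma}

\begin{proof}
Count critical points with multiplicity. Away from them $\Delta u=1-e^{-2u}$, where $\Delta$ is the hyperbolic Laplacian. At them $u$ has logarithmic poles, and $u\to0$ at $\partial\D$. So $u$ is at most the sum of the Green's functions with poles at the $\gamma$. This gives $R_0$ such that $u\le1$ outside the $R_0$-neighbourhood of the critical points. In that region $\Delta u\ge\frac34u$.

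On the other hand, $\varphi=\sum_\gamma e^{-\frac32\dist(\cdot,\gamma)}$ satisfies $\Delta\varphi\le\frac34\varphi$, because $\frac94-\frac32\coth t\le\frac34$. The maximum principle gives $u\le e^{\frac32R_0}\varphi$ in the region.
\end{proof}

\begin{lemma}\label{approach}
There is $R=R(d,\Lambda)$ such that, if $z\in K$ and $\dist_n(z_i,\Crit)\ge R$ for $0\le i<j$, then $\ell_n^j(z)\le1$.
\end{lemma}

\begin{proof}
Take $R\ge\max(R_0,1)$ and use induction on $j$, the case $j=0$ being trivial. The constants below depend only on $d$ and $\Lambda$. For $0\le i<j$ put
$$u_i=\ell^1_{n+j-i-1}(z_i),\qquad U_i=u_i+\dots+u_{j-1}=\ell_n^{j-i}(z_i),\qquad \beta_i=\log\frac{\rho_{n+j-i}(z_i)}{\rho_n(z_i)}\ge0 .$$
By induction $U_i\le1$ for $i\ge1$. By Lemma \ref{blaschke}, $u_0\le1$, so $U_0\le2$.

We first estimate $u_i$. Let $\gamma$ be a critical point in the component of $\Omega_{n+j-i}$ containing $z_i$. Put $t=\dist_n(z_i,\gamma)$ and $t'=\dist_{n+j-i}(z_i,\gamma)$. In Riemann coordinates centred at $z_i$, the inclusion $\Omega_{n+j-i}\subset\Omega_n$ is a univalent self-map of $\D$ with derivative of modulus $e^{-\beta_i}$ at $0$. Compose it with a suitably rotated Koebe function and apply the growth theorem. This gives $e^{2t}-1\le e^{-\beta_i}(e^{2t'}-1)$. Hence, by Lemma \ref{blaschke},
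\begin{equation}\label{ui}
u_i\le Ce^{-\frac34\beta_i}\sum_{\gamma\in\Crit}e^{-\frac32\dist_n(z_i,\gamma)} .
\end{equation}

Next let $i_1<\dots<i_p<j$ be times at which $z_i$ lies in one and the same hyperbolic ball of radius $1$ in $\Omega_n$, and at which $\beta_i$ has the same integer part. For $i<i'$ the definitions give
$$|(f^{i'-i})'(z_i)|=\frac{\rho_n(z_i)}{\rho_n(z_{i'})}\,e^{\beta_i-\beta_{i'}-U_i+U_{i'}} .$$
So $|(f^{i_l-i_1})'(z_{i_1})|$ is comparable to $1$ for every $l$. By induction $\ell_n^{i_p-i_1}(z_{i_1})\le1$. By (L), $f^{i_p-i_1}$ is univalent on a disk about $z_{i_1}$ of radius comparable to $1/\rho_n(z_{i_p})$, and hence so is every $f^{i_l-i_1}$. Lemma \ref{returns} now gives $p\le M$, where $M$ does not depend on $R$.

Finally, for each integer $t$, the set $\{t\le\dist_n(\cdot,\gamma)<t+1\}$ is covered by $Ce^t$ balls of radius $1$. Summing \eqref{ui} therefore gives
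$$U_0\le CM\sum_{k\ge0}e^{-3k/4}\sum_{t\ge R-1}e^te^{-3t/2}\le C'e^{-R/2}.$$
This is at most $1$ when $R$ is large.
\end{proof}

\begin{lemma}\label{ball}
Let $E\subset J$ be forward invariant and let $z\in E$ be a density point of $E$. For each $n$ there is a first time $j=j(n)$ with $\dist_n(z_j,\Crit)<R$, and
$$\dens\bigl(E,B_n(z_{j(n)},r_1)\bigr)\to1\qquad\text{as }n\to\infty .$$
\end{lemma}

\begin{proof}
Lemma \ref{approach} and (L) apply at every time $j$ up to and including the first such time. Since $f(E)\subset E$, Koebe's theorem gives
$$1-\dens(E,B_n(z_j,r_1))\le C\bigl(1-\dens(E,D(z,r_0/\rho_{n+j}(z)))\bigr).$$
The right side tends to $0$ as $n+j\to\infty$. This proves the second assertion.

If there were no first time for some $n$, we could let $j\to\infty$ with $n$ fixed. The balls $B_n(z_j,r_1)$ contain Euclidean disks of a fixed radius. So $J$ would have full measure in some disk, which is impossible because $J$ is closed and nowhere dense.
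\end{proof}

Part (a) of Theorem \ref{main} follows. Given finitely many disjoint forward invariant sets of positive area, choose a density point in each and take $n$ large. By Lemma \ref{ball}, the resulting points $z_{j(n)}$ must be at mutual hyperbolic distance at least $r_1/2$. They lie in at most $d-1$ hyperbolic balls of radius $R$. So their number is bounded in terms of $d$ and $\Lambda$.

Lemma \ref{ball} produces a ball near a critical point, but this ball need not contain the critical point. Part (b) requires a different argument.

\begin{lemma}\label{dense}
Let $E\subset J$ be forward invariant with positive area. There is a constant $C_0$ such that, for every large $\Theta$, some disk $D(\gamma,s)$ with $\gamma\in\Crit$ satisfies
$$\dens(E,D(\gamma,s))\ge1-C_0\Theta^{-2/d}.$$
\end{lemma}

\begin{proof}
Put $\eps=10^{-4}/\Theta$, and let $z\in E$ be a density point whose orbit avoids $\Crit$. We shall choose a large integer $k$, then an integer $L\ge9$ with $L\le Ck$, and then let an integer $l$ tend to infinity. Constants $C$, and comparisons $\asymp$, may depend on $\Theta$ and $d$ but not on $k$, $L$ or $l$.

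\emph{Step 1: a window of times.}
Let $m_l$ be the first $i$ for which $f^i$ is not univalent on $D(z,2^{-l})$. It is finite because $z\in J$, and it tends to infinity with $l$. Put $T_l=m_{l+1}-m_l$. There are arbitrarily large $l$ with
\begin{equation}\label{record}
T_l\ge1\qquad\text{and}\qquad T_{l'}\le T_l\quad\text{for }l-L\le l'\le l .
\end{equation}
Indeed, if $(T_l)$ is unbounded we take its records, and otherwise we take large $l$ at which it attains its upper limit. Consider only such $l$.

Put $i_0=m_{l-L}-1$, so that $f^{i_0}$ is univalent on $D(z,2^{L-l})$. Fix $i$ with $m_l\le i<m_{l+1}$, and write
$$q=i-i_0\le T:=(L+1)T_l,\qquad s_i=2^{-l}|(f^i)'(z)|,\qquad \sigma=2^{-l}|(f^{i_0})'(z)| .$$
Let $\chi$ be the branch of $f^{-q}$ taking $z_i$ to $z_{i_0}$, and let $D(z_i,R_i)$ be the largest disk about $z_i$ to which it extends. Then
$$s_i/8\le R_i\le64s_i .$$
The lower bound holds because $f^i$ is univalent on $D(z,2^{-l-1})$. If the upper bound failed, Koebe's theorem would give
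$$\chi(D(z_i,32s_i))\subset D(z_{i_0},128\sigma)\subset f^{i_0}(D(z,2^{L-l})).$$
The branch of $f^{-i}$ taking $z_i$ to $z$ would then exist on $D(z_i,32s_i)$, and its image would contain $D(z,2^{-l})$. This contradicts $i\ge m_l$.

\emph{Step 2: a binary tree of critical values.}
A \emph{marked disk} is a disk $D(y,t)$ carrying a branch $\chi$ of $f^{-q}$, together with a boundary point $x$ across which that branch does not extend. Necessarily $x\in P_T$. The disk $D(z_i,R_i)$, with such a boundary point, is generation $0$.

Given a marked disk, consider the annulus
$$\mathcal A=\{100\eps t<|w-x|<t/100\}.$$
Its radii have ratio $\Theta$. On each circle $|w-x|=\text{const}$ in $\mathcal A$, start from the point of the segment $[x,y]$ and move $w$ through $d$ full turns, continuing $\chi$ on the disks $D(w,\eps t)$. Call the marked disk \emph{terminal} if no singularity is met on any of these circles.

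If it is not terminal, we give it two children of radius $\eps t$. The first is a disk $D(w,\eps t)$ at which one of these continuations first meets a singularity, marked at that singularity. The second is the disk inside $D(y,t)$ tangent to it at $x$, with the same branch and the same mark $x$.

Carry out this construction for $k$ generations, as far as it goes. Each new disk, including the disks along the continuations, is linked to its parent by a chain of at most $C$ overlapping disks of comparable radii carrying univalent branches. So Koebe's theorem gives, for each such disk $D(w,t')$,
$$C^{-k}\sigma\le t'|\chi'(w)|\le C^k\sigma,\qquad \chi\bigl(D(w,\tfrac34t')\bigr)\subset D(z_{i_0},C^k\sigma).$$
We can therefore choose $L\le Ck$ so that all these images lie in $f^{i_0}(D(z,2^{L-l}/4))$. Composing with the inverse of $f^{i_0}$ gives a branch of $f^{-i}$. It maps $D(w,t'/2)$, with bounded distortion, to a subset of $D(z,2^{L-l})$ that contains a disk of radius $C^{-k}2^{-l}$. Since $z$ is a density point, for fixed $k$ we obtain:
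\begin{equation}\label{pull}
\text{the density of $E$ in all these pull-backs tends to $1$ as $l\to\infty$.}
\end{equation}

\emph{Step 3: some marked disk is terminal.}
Suppose that, for every $i\in[m_l,m_{l+1})$, no disk of generation less than $k$ is terminal. The marks of the two children of a disk of radius $t$ are at least $99\eps t$ apart, and each is within $t/50$ of the parent's mark. The marks of all descendants of a child lie within $\eps t/25$ of that child's mark. So generation $k$ has $2^k$ distinct marks. They form two groups of $2^{k-1}$ points of $P_T\cap D(z_i,2R_i)$. Each group has diameter at most $\eps R_i/10$, and the two groups are at least $98\eps R_i$ apart.

We use the nine standard dyadic grids shifted by thirds. They have the property that every disk lies in a square of comparable size from one of them. Choose such a square for $D(z_i,2R_i)$. Call a square \emph{heavy} if it contains at least $2^{k-3}$ points of $P_T$, and \emph{branching} if at least two of its four children are heavy.

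At a side length between $\eps R_i$ and $2\eps R_i$, each group meets at most four squares of the chosen grid, so it gives a heavy square. These two heavy squares are distinct. The smallest square $Q_i$ containing both is therefore branching. Its side is $\asymp s_i$, and it lies within distance $Cs_i$ of $z_i$.

In one grid, any $p$ branching squares contain at least $p+1$ pairwise disjoint heavy squares. So the nine grids have at most $9dT/2^{k-3}$ branching squares altogether. Hence one square equals $Q_i$ for at least
$$\frac{T_l\,2^{k-3}}{9dT}=\frac{2^{k-3}}{9d(L+1)}$$
values of $i$. For all of them $f^i$ is univalent on $D(z,2^{-l-1})$. So Lemma \ref{returns} bounds their number independently of $k$. Since $L\le Ck$, this is a contradiction when $k$ is large.

Fix such a $k$. For every large $l$ satisfying \eqref{record}, there is then a terminal disk $D(y,t)$ for some $i$. Let $\chi$ be its branch and $x$ its mark.

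\emph{Step 4: a terminal disk yields the critical point.}
Put $V_0=D(x,t/100)$. For $0\le p\le q$, let $\chi_p=f^{q-p}\circ\chi$, and let $V_p$ be the component of $f^{-p}(V_0)$ containing $\chi_p(V_0\cap D(y,t))$. Each $V_p$ is simply connected. Since $\chi$ does not extend across $x$, there is a least $p\ge1$ for which $f^p:V_p\to V_0$ is not univalent. This map is proper, of degree between $2$ and $d$, and its critical points are critical points of $f$.

The continuation of $\chi_p$ around $\mathcal A$ closes up after at most $d$ turns. It sweeps out an annulus $\mathcal A'\subset V_p$ that covers $\mathcal A$ without branching. The preimage in $V_p$ of a thin collar of $\partial V_0$ is connected, so $\mathcal A'$ is the whole preimage of $\mathcal A$ in $V_p$. Thus $V_p\setminus\mathcal A'$ is a continuum containing a critical point $\gamma$ of $f$, and $\mathcal A'$ has modulus at least $(\log\Theta)/(2\pi d)$.

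Let $\psi:\D\to V_p$ be conformal with $\psi(0)=\gamma$, and put $s=|\psi'(0)|/4$. Then $D(\gamma,s)\subset V_p$. By the theorems of Gr\"otzsch and Koebe,
$$\dens\bigl(V_p\setminus\mathcal A',D(\gamma,s)\bigr)\le\tfrac12C_0\Theta^{-2/d},$$
where $C_0$ is an absolute constant.

The annulus $\mathcal A'$ is covered by at most $C$ sets $Y=\chi_p(D(w,\eps t/2))$ coming from the continuation. Each $Y$ is the image under $f^{i-p}$, with bounded distortion, of one of the pull-backs in \eqref{pull}. So $\dens(E,Y)\to1$ as $l\to\infty$. Moreover $\chi_p$ is univalent on $D(w,\eps t)$ and omits $\gamma$ there. Hence any $Y$ that meets $D(\gamma,s)$ has diameter at most $Cs$. It follows that
$$\Area\bigl((\mathcal A'\cap D(\gamma,s))\setminus E\bigr)=o(s^2)\qquad\text{as }l\to\infty,$$
which proves the lemma.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Let $\Theta\to\infty$ in Lemma \ref{dense}. The radii $s$ must tend to $0$, because $J$ is compact and nowhere dense. As $\Crit$ is finite, this gives the first assertion of (b). Near a critical point $f$ is a power map in a conformal coordinate. So a set on which $f$ is injective has upper density at most $1/2$ there, which gives the second assertion.

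For (c), let $f(z)=z^d+c$, and let $E,E'\subset J$ be forward invariant sets of positive area. By (b) we have $0\in J$. So $K$ is connected and $s_n:=1/\rho_n(0)$ decreases to $0$.

The ratios $s_n/s_{n+1}$ are bounded. To see this, let $\psi:\D\to\Omega_n$ be conformal with $\psi(0)=0$. The subharmonic function $d^nG\circ\psi$ is at most $1$. It vanishes on the continuum $\psi^{-1}(K)$, which contains $0$ and, for large $n$, meets the circle $|w|=1/2$. By Beurling's estimate it is at most $C|w|^{1/2}$. So $\Omega_{n+1}$ contains the image under $\psi$ of a fixed disk about $0$, as required.

By Koebe's theorem, the ball given by Lemma \ref{ball} for $E'$ lies in $D(0,Cs_n)$ and has area at least $s_n^2/C$, with $C$ independent of $n$. Therefore
$$\liminf_{s\to0}\dens(E',D(0,s))>0 .$$
By (b), $E$ has upper density $1$ at $0$. Hence $\Area(E\cap E')>0$.

Finally, apply Lemma \ref{ball} with $E=J$. It shows that almost every orbit in $J$ accumulates at $0$, so its $\omega$-limit set contains the postcritical set. The opposite inclusion is Lyubich's theorem that almost every orbit in a Julia set other than the sphere converges to the postcritical set; see \cite{Ly} and \cite[Theorem 3.9]{McM}. This completes the proof of Theorem \ref{main}.

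\begin{remark}
The gap was used only through Lemma \ref{identity}, and it is equivalent to the conclusion of that lemma. Indeed, a multiplier very close to the unit circle has a power close to $1$, and the corresponding iterate is close to the identity on a small disk. Removing the hypothesis therefore requires an analysis of the regions where an iterate is almost the identity. The argument above also leaves open whether $N(d,\Lambda)$ can be replaced by $d-1$, the number of critical points.
\end{remark}

\end{document}
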